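\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}

\theoremstyle{definition}
\newtheorem{theoremintro}{Theorem}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Example}{Example}

\title[On the continuation of harmonic maps]{On the continuation of harmonic maps and of minimal isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Calabi \cite{Calabi53} says that holomorphic isometric immersions into complex space forms are global objects. If $M$ is a simply connected K\"ahler manifold with real analytic metric, then any such immersion defined near one point of $M$ extends to all of $M$.

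Complex submanifolds of K\"ahler manifolds are minimal, so one is led to the corresponding question in Riemannian geometry: \emph{does a minimal isometric immersion of a small open subset of a simply connected analytic Riemannian manifold extend to the whole manifold?} Elliptic regularity does not answer it. The immersion is a harmonic map with bounded differential, but such a map can have a natural boundary even when all of its derivatives are bounded.

Positive answers are known in special situations. Wallach \cite{Wallach} treated open subsets of round spheres immersed in round spheres. Bryant \cite{Bryant} classified the local minimal immersions of surfaces of constant curvature into real space forms. For surfaces in $\R^3$ one can use the Ricci condition, see \cite{MM}. On the K\"ahler side, Hulin \cite{Hulin} and Mok \cite{Mok} proved extension theorems for Einstein submanifolds of projective space and for isometries of Bergman metrics. All these results rely on a linear or projective model of the target.

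In this article we answer the question positively in every dimension and codimension, for every complete analytic target. In fact only the trace of the pull-back metric matters. The main points are the following:
\begin{itemize}
\item a harmonic map can be continued as far as its energy density can;
\item Calabi's extension theorem holds for minimal submanifolds, and for arbitrary complete analytic K\"ahler targets;
\item global invariants of a closed manifold, such as its spectrum, obstruct minimal immersions of arbitrarily small pieces of it.
\end{itemize}
To our knowledge the question was open in this generality, although we do not know a source that records it as a formal conjecture.

Throughout the paper, \emph{analytic} means real analytic, Riemannian manifolds are connected and of positive dimension, and a \emph{domain} is a nonempty connected open set.

\subsection{Harmonic maps with given energy density}

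Let $(M,g)$ and $(N,h)$ be analytic Riemannian manifolds, and let $\tau(\varphi)=\operatorname{tr}_g\nabla d\varphi$ be the tension field of a map $\varphi$. We consider the equation
\begin{equation}\label{eq:tension}
\tau(\varphi)=V(x,\varphi,d\varphi).
\end{equation}
Here $V(x,y,\ell)\in T_yN$ is defined for $\ell\in \operatorname{Hom}(T_xM,T_yN)$, and in analytic charts it is a polynomial in $\ell$ whose coefficients are analytic in $(x,y)$. Harmonic maps correspond to $V=0$.

\begin{theoremintro}\label{thm:main}
Let $M$ and $N$ be analytic Riemannian manifolds, with $M$ simply connected and $N$ complete, and let $E\colon M\to\R$ be analytic. Let $\varphi\colon U\to N$ be a smooth solution of \eqref{eq:tension} on a domain $U\subset M$, such that $|d\varphi|^2=E$ on $U$.

Then $\varphi$ extends uniquely to a smooth solution of \eqref{eq:tension} on $M$. The extension is analytic and satisfies $|d\varphi|^2=E$.
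\end{theoremintro}

There is no assumption on the curvature or on the symmetries of either manifold, and $M$ need not be complete.

\subsection{Minimal and holomorphic isometric immersions}

An isometric immersion has constant energy density, so Theorem \ref{thm:main} answers our question.

\begin{theoremintro}\label{thm:minimal}
Let $M$ and $N$ be analytic Riemannian manifolds, with $M$ simply connected and $N$ complete, and let $U\subset M$ be a domain.
\begin{enumerate}
\item Every minimal isometric immersion $U\to N$ extends uniquely to a minimal isometric immersion $M\to N$.
\item If $N$ is oriented and $\dim N=\dim M+1$, the same holds for isometric immersions of constant mean curvature.
\item If $M$ and $N$ are K\"ahler, the same holds for holomorphic isometric immersions.
\end{enumerate}
\end{theoremintro}

For instance, (3) applies to every complete K\"ahler--Einstein target. No embedding of the target into a projective space is needed.

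\subsection{Local obstructions and local rigidity}

Global theorems now become local ones. We give three examples.

\begin{theoremintro}\label{thm:local}
Let $M$ be a closed analytic Riemannian manifold of dimension $m$ with finite fundamental group, and let $U\subset M$ be a domain.
\begin{enumerate}
\item There is no minimal isometric immersion of $U$ into a complete analytic manifold of nonpositive sectional curvature.
\item If $U$ has a minimal isometric immersion into a round sphere of radius $r$, then $m/r^2$ is a Laplace eigenvalue of the universal cover of $M$.
\item Suppose that $M$ is a round sphere, and let $\pi\colon U\to N$ be a Riemannian submersion with minimal fibers onto an open subset of a complete analytic manifold $N$, with $0<\dim N<m$. Then the components of the fibers of $\pi$ are open subsets of the fibers of a Hopf fibration.
\end{enumerate}
\end{theoremintro}

In (1) the Gauss equation alone need not give any obstruction, since $U$ may be negatively curved.

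\subsection{Archimedean systems}

Theorem \ref{thm:main} comes from a statement on general systems of analytic differential equations. We call a system \emph{Archimedean} if each derivative of the unknown is bounded for an algebraic reason, namely by an identity involving sums of squares (Definition \ref{def:arch}). In Section 3 we show that \eqref{eq:tension}, together with the constraint $|d\varphi|^2=E$, is Archimedean.

These bounds come with no control on their growth in the order of the derivative, so they do not directly give a radius of convergence. Section 4 overcomes this difficulty: Theorem \ref{thm:arch} shows that the analytic solution germs of any Archimedean system extend smoothly to a neighbourhood of uniform size. The proof places the jets of a solution in a compact set on which the total derivatives generate commuting Lipschitz flows.

Several ingredients are borrowed. The recursive computation of the norms of higher derivatives is in the spirit of Calabi \cite{Calabi67} and Bryant \cite{Bryant}. The ranking of derivatives is the standard one of differential algebra \cite{Kolchin}. The use of the ideal of the diagonal to detect Lipschitz functions goes back to Pham and Teissier \cite{PT}. The formal exponential of a derivation is used much as in Seidenberg \cite{Seidenberg}, and the invariance criterion for closed sets is due to Nagumo \cite{Nagumo}.

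\section{Archimedean systems of differential equations}

\subsection{Bounded elements}

Let $B$ be a commutative $\R$-algebra. An element $f\in B$ is \emph{bounded} if there is a real $C>0$ such that both $C+f$ and $C-f$ are sums of squares in $B$. The next lemma is standard, see \cite[Chapter 5]{Marshall}.

\begin{Lemma}\label{lem:bounded}
The bounded elements form a subalgebra of $B$. If $f_1^2+\dots+f_s^2$ is bounded, then each $f_j$ is bounded.
\end{Lemma}

\begin{proof}
The bounded elements form a vector space containing $\R$. The identity
\[
2C(C^2-f^2)=(C+f)^2(C-f)+(C-f)^2(C+f)
\]
shows that this space is closed under squares, hence under products. If $C-\sum f_j^2$ is a sum of squares, then so is each $C-f_j^2$, and therefore so is
\[
C+1\pm 2f_j=(C-f_j^2)+(f_j\pm1)^2.\qedhere
\]
\end{proof}

\subsection{Differential polynomials}

Let $Q\subset\R^m\times\R^n$ be a closed cube, with coordinates $(x,u)$. Let $\cO$ be the ring of germs along $Q$ of analytic functions. We set
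\[
\cR=\cO\big[u^a_\alpha:\ 1\le a\le n,\ \alpha\in\mathbb N^m,\ |\alpha|\ge1\big].
\]
We call $u^a_\alpha$ a \emph{variable of order $|\alpha|$}. The subring generated by $\cO$ and by the variables of order at most $k$ is denoted by $\cR_k$, so $\cR_0=\cO$. The total derivatives
\[
D_i=\frac{\partial}{\partial x^i}+\sum_{a,\ |\alpha|\ge0}u^a_{\alpha+e_i}\frac{\partial}{\partial u^a_\alpha},\qquad u^a_0=u^a,
\]
are commuting derivations of $\cR$, and $D_i\cR_k\subset\cR_{k+1}$.

If $w$ is a smooth map whose graph lies in $Q$, we write $P[w]$ for the function of $x$ obtained from $P\in\cR$ by substituting $\partial^\alpha w^a$ for $u^a_\alpha$. Then $(D_iP)[w]=\partial_i(P[w])$.

A \emph{system} is a subset $\Sigma\subset\cR$, and $w$ is a \emph{solution} if $P[w]=0$ for all $P\in\Sigma$. Let $\cB$ be the quotient of $\cR$ by the ideal generated by all $D^\alpha P$ with $P\in\Sigma$ and $|\alpha|\ge0$. The $D_i$ act on $\cB$. We denote by $\cB_k$ the image of $\cR_k$.

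\begin{Definition}\label{def:arch}
The system $\Sigma$ is \emph{Archimedean} if every element of $\cB$ is bounded.
\end{Definition}

The elements of $\cB_0$ are always bounded: for $f\in\cO$ and $C$ large, the functions $C\pm f$ have square roots in $\cO$.

\subsection{Some results from analytic geometry}

We will use the following three facts.

\begin{itemize}
\item[(F1)] \emph{Noetherianity} (Frisch \cite{Frisch}). The ring $\cO$ is Noetherian. So is the ring of analytic functions on a compact analytic manifold.

\item[(F2)] \emph{Uniformization} (Hironaka; see \cite[Theorem 0.1 and Corollary 4.9]{BM}). A compact subanalytic set is the image of a compact analytic manifold under an analytic map. Moreover, let $\delta$ be an analytic function on a compact analytic manifold $Y_0$ that vanishes identically on no component. Then there are a compact analytic manifold $Y$ and an analytic surjection $Y\to Y_0$ such that the pull-back of $\delta$ has normal crossings. This means that near each point it is a unit times a monomial in suitable coordinates.

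\item[(F3)] \emph{Approximation} (Artin \cite{Artin}). Let $P_1,\dots,P_s$ be analytic near $z_0\in\R^\nu$, and let $\hat c\in\R[[t]]^\nu$ satisfy $\hat c(0)=z_0$ and $P_j(\hat c)=0$ for all $j$. Then for every $l\ge1$ there is a convergent solution of the same equations that is congruent to $\hat c$ modulo $t^l$.
\end{itemize}

\section{Harmonic maps with given energy density}

Choose analytic charts on $M$ and $N$, and a closed cube $Q$ in the product chart. Put $\Lambda=\sum g^{ij}(x)D_iD_j$. For $k\ge1$ define
\[
S_k=\sum h_{ab}(u)\,g^{i_1j_1}\cdots g^{i_kj_k}\,(D_{i_1}\cdots D_{i_k}u^a)(D_{j_1}\cdots D_{j_k}u^b)\in\cR_k .
\]
Equation \eqref{eq:tension} and the constraint $|d\varphi|^2=E$ take the form
\begin{equation}\label{eq:system}
\Lambda u^a=G^a\quad(a=1,\dots,n),\qquad S_1=E,
\end{equation}
where $G^a\in\cR_1$ collects $V$ and the terms with Christoffel symbols.

\begin{Proposition}\label{prop:arch}
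The system \eqref{eq:system} is Archimedean.
\end{Proposition}

We work in the quotient ring $\cB$. For $k\ge1$, let $\cL_k$ be the $\cB_{k-1}$-module generated by $1$ and by the variables of order $k$. Thus $\cB_{k-1}\subset\cL_k\subset\cB_k$.

\begin{Lemma}\label{lem:bochner}
For every $k\ge1$ one has $S_k\in\cL_k$.
\end{Lemma}

\begin{proof}
We first show that $\Lambda$ raises the order by at most one. Let $|\alpha|=k\ge1$ and apply $D^\alpha$ to the equation $\Lambda u^a=G^a$. Both $D^\alpha G^a$ and $D^\alpha\Lambda u^a-\Lambda u^a_\alpha$ belong to $\cL_{k+1}$. Hence
\begin{equation}\label{eq:lambda}
\Lambda v\in\cL_{k+1}\qquad\text{for every variable $v$ of order $k\ge1$.}
\end{equation}
Since also $\Lambda u^a\in\cB_1$, the chain rule gives $\Lambda\cB_{k-1}\subset\cB_k$ for all $k\geq 1$.

For $P\in\cB_{k-1}$ and a variable $v$ of order $k$, we get
\[
\Lambda(Pv)=P\,\Lambda v+2\sum g^{ij}D_iP\,D_jv+v\,\Lambda P\in\cL_{k+1}.
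\]
Therefore $\Lambda\cL_k\subset\cL_{k+1}$.

Next, $S_k$ is a sum of terms $c\,vv'$, where $c\in\cO$ and $v,v'$ are variables of order $k$. By \eqref{eq:lambda} and the Leibniz rule,
\[
\Lambda(c\,vv')-2c\sum g^{ij}D_iv\,D_jv'\in\cL_{k+1}.
\]
Summing over the terms, we obtain $\Lambda S_k-2S_{k+1}\in\cL_{k+1}$. So $S_k\in\cL_k$ implies $S_{k+1}\in\cL_{k+1}$. The induction starts from $S_1=E\in\cB_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arch}]
We show by induction on $k$ that all elements of $\cB_k$ are bounded. This is known for $k=0$. Assume it for $k-1$.

The matrices $(g^{ij})$ and $(h_{ab})$ are positive definite, so they have invertible analytic square roots near $Q$. Hence $S_k=\sum_\mu y_\mu^2$, where the $y_\mu$ generate the same $\cO$-module as the variables of order $k$. By Lemma \ref{lem:bochner} there are $b,b_\mu\in\cB_{k-1}$ with $S_k=b+2\sum b_\mu y_\mu$. Thus
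\[
\sum_\mu(y_\mu-b_\mu)^2=b+\sum_\mu b_\mu^2\in\cB_{k-1}.
\]
By Lemma \ref{lem:bounded}, each $y_\mu-b_\mu$ is bounded. Hence so are the $y_\mu$, the variables of order $k$, and all elements of $\cB_k$.
\end{proof}

\section{Integration of Archimedean systems}

Let $\Sigma$ be any Archimedean system on $Q$. Fix $L\ge1$ such that $L\pm v$ are sums of squares in $\cB$ for every variable $v$ of order one. In this section we prove the following result.

\begin{Theorem}\label{thm:arch}
Let $w$ be the germ at $x_0$ of an analytic solution of $\Sigma$. Suppose that $(x_0,w(x_0))\in Q$ is at distance $\rho>0$ from $\partial Q$ in the sup norm.

Then $w$ is the germ of a smooth solution defined on
\[
\Big\{x\in\R^m:\ \sum_i|x^i-x_0^i|<\rho/L\Big\}.
\]
\end{Theorem}

Let $\mathfrak p$ be the kernel of the homomorphism $P\mapsto P[w]$ from $\cR$ to the ring of convergent power series at $x_0$. It is a prime ideal, stable under the $D_i$. Set $A=\cR/\mathfrak p$ and let $A_k$ be the image of $\cR_k$. Since $A$ is a quotient of $\cB$, all its elements are bounded.

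Let $K$ and $K_k$ be the fraction fields of $A$ and $A_k$. The $D_i$ extend to derivations of $K$. The field $K$ can be ordered, because $A$ embeds in a ring of real power series, which is ordered by the sign of the lexicographically first nonzero coefficient.

\subsection{Reduction to a finite order}

\begin{Lemma}\label{lem:finite}
There are $k\ge1$ and a nonzero $\delta\in A_k$ such that $A\subset A_k[1/\delta]$.
\end{Lemma}

\begin{proof}
Order the variables $u^a_\alpha$ lexicographically by $(|\alpha|,a,\alpha)$. Each variable has finitely many predecessors, one has $v<D_iv$, and $v'<v$ implies $D_iv'<D_iv$. Let $K_{<v}$ be the subfield of $K$ generated by $K_0$ and the predecessors of $v$. Since $D_iK_0\subset K_1$ and $D_iv$ has order at least two, we have
\[
D_i(K_{<v})\subset K_{<D_iv}.
\]

Call $v$ \emph{principal} if it is algebraic over $K_{<v}$. In this case let $p$ be its minimal polynomial. Differentiating $p(v)=0$ and using $p'(v)\ne0$, we find that $D_iv\in K_{<D_iv}$.

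Every subset of $\mathbb N^m$ has finitely many minimal elements for the componentwise order (Dickson's lemma). So there is $k\ge1$ such that each principal variable of order greater than $k$ is a proper derivative of a principal variable. Consequently, a variable $v$ of order greater than $k$ either lies in $K_{<v}$ or is transcendental over it. This shows that $K$ is a purely transcendental extension of $K_k$, with a transcendence basis made of variables.

Suppose that this basis contains an element $v$. Then $K=K'(v)$, where $v$ is transcendental over a subfield $K'\supset\R$. Order $K'$, and extend the ordering to $K$ so that $v$ is larger than every element of $K'$. This is absurd, since $C-v$ is a sum of squares for some real $C$. Hence $K=K_k$.

Let $\delta\in A_k$ be a common denominator of the finitely many variables of order $k+1$. Then $A_k[1/\delta]$ contains $A_{k+1}$, so it is stable under the $D_i$. Therefore it contains $A$.
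\end{proof}

Let $J$ be the product of $Q$ with the vector space whose coordinates are the variables of order at most $k$. The elements of $\cR_k$ are analytic functions near $J$. By (F1), the ideal $\mathfrak p\cap\cR_k$ has finitely many generators $P_1,\dots,P_s$. Lift $\delta$ to $\cR_k$ and set
\[
Z^\circ=\{z\in J:\ P_1(z)=\dots=P_s(z)=0,\ \delta(z)\ne0\}.
\]
This semianalytic set contains the $k$-jet of $w$ at every $x$ near $x_0$ with $\delta[w](x)\ne0$. Such points $x$ are dense near $x_0$.

Each point of $Z^\circ$ defines a homomorphism $A_k[1/\delta]\to\R$. So each $f\in A$ defines a function on $Z^\circ$, of the form $P/\delta^e$ with $P\in\cR_k$. This function is bounded, because $C\pm f$ are sums of squares for some $C$. In particular the closure $\overline{Z^\circ}$ is compact.

\subsection{A compact Lipschitz model}

\begin{Lemma}\label{lem:lip}
There is a finite list $F=(f_1,\dots,f_d)$ of elements of $A$, beginning with the coordinates of $J$, with the following property. For each $f\in A$ there is $C_f$ such that
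\[
|f(z)-f(z')|\le C_f\,|F(z)-F(z')|\qquad\text{for all }z,z'\in Z^\circ .
\]
\end{Lemma}

\begin{proof}
By (F2), the set $\overline{Z^\circ}$ is the image of a compact analytic manifold. Discard the components on which the pull-back of $\delta$ vanishes identically. The image of the remaining ones is compact and contains $Z^\circ$, so it is still $\overline{Z^\circ}$. Applying (F2) again, we get a compact analytic manifold $Y$ and an analytic map $\sigma$ from $Y$ onto $\overline{Z^\circ}$ such that $\delta\circ\sigma$ has normal crossings. Note that $\sigma^{-1}(Z^\circ)=\{\delta\circ\sigma\neq0\}$.

Let $f=P/\delta^e\in A$. Locally on $Y$, the function $f\circ\sigma$ is the quotient of an analytic function by a monomial. It is bounded, so the monomial divides the numerator. Hence $f\circ\sigma$ extends to an analytic function $\tilde f$ on $Y$.

In the ring of analytic functions on $Y\times Y$, consider the ideal generated by the differences
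\[
\tilde f(y)-\tilde f(y'),\qquad f\in A.
\]
By (F1), it is generated by the differences associated with finitely many elements $f_1,\dots,f_d$. We may add the coordinates of $J$ at the beginning of this list. For each $f\in A$ we can then write
\[
\tilde f(y)-\tilde f(y')=\sum_j a_j(y,y')\big(\tilde f_j(y)-\tilde f_j(y')\big).
\]
The analytic functions $a_j$ are bounded on the compact manifold $Y\times Y$, which gives the inequality.
\end{proof}

Let $Z\subset\R^d$ be the closure of $F(Z^\circ)$. It is compact, and its first $m+n$ coordinates give a projection $Z\to Q$. We call a point of $Z$ \emph{inner} if it projects to the interior of $Q$.

By Lemma \ref{lem:lip}, each $f\in A$ induces a Lipschitz function on $Z$, which we still denote by $f$. This correspondence is an algebra homomorphism, and it sends the class of an element of $\cO$ to the composition of that element with the projection. In particular the maps
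\[
X_i=(D_if_1,\dots,D_if_d)\colon Z\to\R^d,\qquad i=1,\dots,m,
\]
are Lipschitz. We extend them to Lipschitz vector fields on $\R^d$ and denote their flows by $\Phi^i_t$.

\subsection{Invariance of the model}

The set $Z$ may be singular, so we have to check that the flows do not leave it.

\begin{Lemma}\label{lem:arc}
Let $z\in Z$ be inner, let $f\in A$ and let $1\le i\le m$. There is a curve $c\colon(-\varepsilon,\varepsilon)\to Z$ such that
\[
c(t)=z+tX_i(z)+O(t^2),\qquad f(c(t))=f(z)+t\,D_if(z)+O(t^2).
\]
\end{Lemma}

\begin{proof}
We keep the notation of the previous proof. One has $Z=(\tilde f_1,\dots,\tilde f_d)(Y)$, so there is $y\in Y$ lying over $z$. Choose an analytic arc $y(s)$ with $y(0)=y$ along which $\tilde\delta$ does not vanish identically. By the Leibniz rule, the formula
\[
T(q)=\sum_{j\ge0}\widetilde{D_i^jq}\,(y(s))\,\frac{t^j}{j!}
\]
defines an algebra homomorphism $T\colon A\to\R[[s,t]]$, and $T(\delta)\ne0$.

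The ring $\R[[s,t]]$ is factorial, so only finitely many of the primes $s-t^r$ divide $T(\delta)$. Substituting $s=t^r$ for a suitable $r\ge2$, we obtain a homomorphism $\beta\colon A\to\R[[t]]$ such that
\begin{equation}\label{eq:beta}
\beta(\delta)\ne0,\qquad \beta(q)\equiv q(z)+t\,D_iq(z)\pmod{t^2}\quad\text{for all }q\in A.
\end{equation}

Let $\hat c$ be the formal arc whose components are the images under $\beta$ of the coordinates of $J$. We claim that $\beta(P)=P(\hat c)$ for all $P\in\cR_k$. It is enough to check this for $P\in\cO$. Since $Q$ is convex, Taylor's formula at the projection of $z$ writes $P$ as a polynomial of degree less than $l$, plus a combination of centered monomials of degree $l$ with coefficients in $\cO$. Hence $\beta(P)\equiv P(\hat c)$ modulo $t^l$ for every $l$, which proves the claim.

In particular $P_j(\hat c)=0$ for all $j$, while $\delta(\hat c)$ has finite order $\nu$. By (F3), for any $l>\nu$ there is an analytic arc $c_0\equiv\hat c$ modulo $t^l$ with $P_j(c_0)=0$ for all $j$. Then $\delta(c_0)$ has order $\nu$ as well. As $z$ is inner, $c_0(t)\in Z^\circ$ for all small $t\ne0$.

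For $q=P/\delta^e\in A$, the Laurent series
\[
q(c_0)-\beta(q)=\frac{P(c_0)-\beta(q)\,\delta(c_0)^e}{\delta(c_0)^e}
\]
has order at least $l-e\nu$. Choose $l$ so large that this is at least $2$ for $q=f,f_1,\dots,f_d$. By \eqref{eq:beta}, the curve given by $c(0)=z$ and $c(t)=F(c_0(t))$ for $t\ne0$ has the required properties.
\end{proof}

\begin{Lemma}\label{lem:flow}
Let $z\in Z$ project to a point at distance $\rho'>0$ from $\partial Q$. For $L|t|<\rho'$, the point $\Phi^i_t(z)$ belongs to $Z$, and its projection is at distance at most $L|t|$ from that of $z$. Moreover,
\begin{equation}\label{eq:derivative}
\frac{d}{dt}f(\Phi^i_t(z))=D_if(\Phi^i_t(z))\qquad\text{for all }f\in A.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\gamma(t)=\Phi^i_t(z)$, and let $\eta(t)$ be the distance from $\gamma(t)$ to $Z$. For small $t\ge0$, any point $z'\in Z$ nearest to $\gamma(t)$ is inner. Comparing $\gamma$ with the curve through $z'$ given by Lemma \ref{lem:arc}, we find
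\[
\limsup_{s\to0^+}\frac{\eta(t+s)-\eta(t)}{s}\le|X_i(\gamma(t))-X_i(z')|\le C\eta(t).
\]
By Gronwall's inequality, $\eta(t)=0$ for small $t\ge0$. The same argument applies to negative times. Since $Z$ is closed, $\gamma$ stays in $Z$ until its projection reaches $\partial Q$.

At an inner point $\gamma(t)$, take the curve $c$ of Lemma \ref{lem:arc} associated with $f$. Then $\gamma(t+s)-c(s)=o(s)$. As $f$ is Lipschitz on $Z$, we obtain \eqref{eq:derivative}.

Finally, $|D_ix^j|\le1\le L$ and $|D_iu^a|\le L$ on $Z$. So the projection of $\gamma$ moves with speed at most $L$ in the sup norm, and it cannot reach $\partial Q$ while $L|t|<\rho'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:arch}}

\begin{proof}
We proceed in three steps.

\emph{Step 1. The flows commute on $Z$.} Let $z$ and $\rho'$ be as in Lemma \ref{lem:flow}, and let $L(|s|+|t|)<\rho'$. All elements of $A$ are bounded on $Z$. Hence \eqref{eq:derivative} and Taylor's formula give
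\[
f(\Phi^i_t\Phi^j_s z)=\sum_{a+b\le2}\frac{t^as^b}{a!\,b!}\,D_j^bD_i^af(z)+O\big((|s|+|t|)^3\big),
\]
with a constant independent of $z$. Since $D_iD_j=D_jD_i$, taking $f=f_1,\dots,f_d$ yields
\begin{equation}\label{eq:commutator}
|\Phi^i_t\Phi^j_sz-\Phi^j_s\Phi^i_tz|\le C(|s|+|t|)^3.
\end{equation}
Now write $\Phi^i_t=(\Phi^i_{t/l})^l$ and $\Phi^j_s=(\Phi^j_{s/l})^l$. One passes from $\Phi^i_t\Phi^j_s$ to $\Phi^j_s\Phi^i_t$ by $l^2$ exchanges of adjacent factors. By Lemma \ref{lem:flow}, all intermediate points are inner points of $Z$ to which \eqref{eq:commutator} applies. Each exchange thus creates an error $O(l^{-3})$, which the remaining flows multiply by at most $e^{C(|s|+|t|)}$. The total error is $O(1/l)$, so $\Phi^i_t\Phi^j_sz=\Phi^j_s\Phi^i_tz$.

\emph{Step 2. The given germ follows the flows.} For $x$ near $x_0$, set
\[
\zeta(x)=(f_1[w](x),\dots,f_d[w](x)).
\]
Where $\delta[w](x)\ne0$, this is the image under $F$ of the $k$-jet of $w$ at $x$. At such points $\zeta(x)\in Z$ and $\partial_i\zeta(x)=X_i(\zeta(x))$. By continuity both statements hold for all $x$ near $x_0$. Define
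\[
\psi(t)=\Phi^1_{t_1}\cdots\Phi^m_{t_m}(\zeta(x_0)),\qquad \sum_i|t_i|<\rho/L.
\]
By Lemma \ref{lem:flow}, the continuous map $\psi$ takes values in $Z$. By uniqueness for Lipschitz differential equations, $\psi(t)=\zeta(x_0+t)$ for small $t$.

\emph{Step 3. The extension is a solution.} By Step 1, any of the flows in the definition of $\psi$ can be moved to the left. So \eqref{eq:derivative} gives
\[
\partial_i(f\circ\psi)=(D_if)\circ\psi\qquad\text{for all }f\in A.
\]
The right-hand sides are continuous, and by iteration all the functions $f\circ\psi$ are smooth. Also, $x\circ\psi(t)=x_0+t$.

Put $\bar w(x_0+t)=u\circ\psi(t)$. Then $\partial^\alpha\bar w^a(x_0+t)=u^a_\alpha\circ\psi(t)$. Therefore $P[\bar w](x_0+t)=P\circ\psi(t)$ for every $P\in\cR$, where on the right $P$ stands for its class in $A$. The elements of $\Sigma$ vanish in $A$, so $\bar w$ is a solution. By Step 2 it agrees with $w$ near $x_0$.
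\end{proof}

\section{Continuation and geometric consequences}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Smooth solutions of an analytic elliptic system are analytic \cite{Morrey}, and this applies to \eqref{eq:tension}. Uniqueness follows. Moreover, every analytic continuation of $\varphi$ satisfies \eqref{eq:tension} and $|d\varphi|^2=E$. By the monodromy theorem, it suffices to continue $\varphi$ along each piecewise smooth path $\gamma\colon[0,1]\to M$ with $\gamma(0)\in U$.

Suppose that the continuation $\varphi_t$ exists for $0\le t<T$, where $T\le1$. We show that it exists at $T$. The curve $t\mapsto\varphi_t(\gamma(t))$ has speed at most $\sqrt{E(\gamma(t))}\,|\dot\gamma(t)|$, which is bounded. Since $N$ is complete, the curve converges to a point $q$ as $t\to T$.

Choose analytic charts at $\gamma(T)$ and $q$, and a cube $Q$ of half-width $2\rho$ centered at $(\gamma(T),q)$. By Proposition \ref{prop:arch}, the system \eqref{eq:system} on $Q$ is Archimedean. Let $L$ be the corresponding constant.

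For $t$ close to $T$, the point $(\gamma(t),\varphi_t(\gamma(t)))$ lies in $Q$ at distance at least $\rho$ from $\partial Q$. By Theorem \ref{thm:arch}, the germ $\varphi_t$ extends to a smooth, hence analytic, solution on the $\ell^1$-ball of radius $\rho/L$ about $\gamma(t)$. This radius does not depend on $t$. For $t$ close enough to $T$ the ball contains $\gamma([t,T])$, so the continuation exists at $T$.
\end{proof}

\subsection{Isometric immersions and submersions}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Let $m=\dim M$. An isometric immersion has $|d\varphi|^2=m$, and its tension field is the trace of its second fundamental form. In cases (1) and (3) it is therefore harmonic. In case (2), orient $M$. The immersion then satisfies \eqref{eq:tension} with
\[
V(x,y,\ell)=H\,{*}\big(\ell(e_1)\wedge\dots\wedge\ell(e_m)\big),
\]
where $H$ is a constant, $*$ is the Hodge operator of $N$, and $(e_i)$ is a positive orthonormal basis of $T_xM$.

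In all cases Theorem \ref{thm:main} applies with $E=m$. The identity $\varphi^*h=g$ holds on $U$, hence on $M$ by analyticity. In case (3) the same is true of the Cauchy--Riemann equations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
For (1) and (2), shrink $U$ and lift it to the universal cover $\widetilde M$, which is closed. By Theorem \ref{thm:minimal}, a minimal isometric immersion of $U$ extends to a minimal isometric immersion $\varphi$ of $\widetilde M$.

In case (1), lift $\varphi$ to the universal cover of the target. There the squared distance from a point is smooth and has positive definite Hessian. Its composition with $\varphi$ is strictly subharmonic on $\widetilde M$, which is impossible at a maximum point.

In case (2), the Euclidean coordinates of $\varphi$ satisfy $\Delta\varphi=-(m/r^2)\varphi$ by Takahashi's theorem \cite{Takahashi}, and they are not all zero.

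For (3), a Riemannian submersion with minimal fibers is harmonic \cite{ES}, and $|d\pi|^2=\dim N$. By Theorem \ref{thm:main}, $\pi$ extends to the sphere $M$. The identity $d\pi\circ d\pi^*=\mathrm{id}$ persists by analyticity, so the extension is a Riemannian submersion. Its lift to the universal cover of $N$ is a fiber bundle with connected fibers. By Gromoll--Grove \cite{GG} and Wilking \cite{Wilking}, a Riemannian submersion of a round $m$-sphere with connected fibers of dimension between $1$ and $m-1$ is metrically congruent to a Hopf fibration.
\end{proof}

\subsection{On the hypotheses}

The completeness of $N$ and the simple connectedness of $M$ are clearly needed. The following examples concern the other assumptions.

\begin{Example}
In Theorem \ref{thm:main} it is not enough that $E$ be smooth. The series
\[
f(z)=\sum_{j\ge1}e^{-2^{j/2}}z^{2^j}
\]
defines a harmonic map from the unit disc to $\C$ that is smooth up to the boundary. So its energy density extends smoothly to the plane. However, the unit circle is a natural boundary for $f$, by Hadamard's gap theorem.
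\end{Example}

\begin{Example}
The metric of the target must be definite. Let $f$ be a harmonic function on a domain of $\R^m$, with $m\ge2$, that has no harmonic extension to $\R^m$. Then
\[
x\mapsto(x,f(x),f(x))\in\R^m\times\R^{1,1}
\]
is an isometric immersion with zero mean curvature, and it has no such extension to $\R^m$.
\end{Example}

\begin{Example}
Analytic isometric immersions with no condition on the mean curvature need not extend. Let $c$ be a unit speed plane curve with curvature $1/(1-s)$, for $s<1$. The cylinder $(s,t)\mapsto(c(s),t)$ is an analytic isometric immersion of a half-plane into $\R^3$. It has no $C^2$ extension to $\R^2$.
\end{Example}

\begin{thebibliography}{99}

\bibitem{Artin} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968), 277--291.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

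\bibitem{Bryant} R. L. Bryant, \emph{Minimal surfaces of constant curvature in $S^n$}, Trans. Amer. Math. Soc. 290 (1985), 259--271.

\bibitem{Calabi53} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953), 1--23.

\bibitem{Calabi67} E. Calabi, \emph{Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. 1 (1967), 111--125.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{Frisch} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967), 118--138.

\bibitem{GG} D. Gromoll and K. Grove, \emph{The low-dimensional metric foliations of Euclidean spheres}, J. Differential Geom. 28 (1988), 143--156.

\bibitem{Hulin} D. Hulin, \emph{Sous-vari\'et\'es complexes d'Einstein de l'espace projectif}, Bull. Soc. Math. France 124 (1996), 277--298.

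\bibitem{Kolchin} E. R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem{Marshall} M. Marshall, \emph{Positive polynomials and sums of squares}, Math. Surveys Monogr. 146, Amer. Math. Soc., 2008.

\bibitem{Mok} N. Mok, \emph{Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. 14 (2012), 1617--1656.

\bibitem{MM} A. Moroianu and S. Moroianu, \emph{Ricci surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015), 1093--1118.

\bibitem{Morrey} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958), 198--218.

\bibitem{Nagumo} M. Nagumo, \emph{\"Uber die Lage der Integralkurven gew\"ohnlicher Differentialgleichungen}, Proc. Phys.-Math. Soc. Japan 24 (1942), 551--559.

\bibitem{PT} F. Pham and B. Teissier, \emph{Fractions lipschitziennes d'une alg\`ebre analytique complexe et saturation de Zariski}, Centre de Math\'ematiques de l'\'Ecole Polytechnique, 1969.

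\bibitem{Seidenberg} A. Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. 16 (1966), 167--173.

\bibitem{Takahashi} T. Takahashi, \emph{Minimal immersions of Riemannian manifolds}, J. Math. Soc. Japan 18 (1966), 380--385.

\bibitem{Wallach} N. R. Wallach, \emph{Extension of locally defined minimal immersions into spheres}, Arch. Math. 21 (1970), 210--213.

\bibitem{Wilking} B. Wilking, \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. 144 (2001), 281--295.

\end{thebibliography}

\end{document}
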